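# Multistage Plans for X-Ray Tomography of Images with Edges

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine, up to logarithmic factors, how much can be gained in X-ray tomography by choosing rays in the light of earlier measurements. The image is Hölder smooth on either side of an unknown Hölder hypersurface. We obtain the minimax rate in every dimension, for every fixed number of stages and for fully sequential scans. For planar images with $C^2$ pieces and $C^2$ edges, $n$ rays chosen in advance give the Candès–Donoho squared error $n^{-2/5}$. Two stages give $n^{-14/25}$, three stages give $n^{-4/7}$, and no sequential scan does better. When the edges are at least $C^2$ and the pieces are smooth enough, adaptive tomography attains the rate of directly observed random pixels, so that the ill-posedness of the problem disappears from the exponent. The results also hold for photon counts.

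## 1. Introduction

Reconstruction from noisy line integrals is among the most widely used statistical inverse problems. Consider a scanner that sends a pencil beam through a specimen made of two materials. Every ray costs time and radiation dose. The interface between the materials is visible mainly in rays that graze it (Quinto, 1993), and these are a small fraction of all rays. It is therefore natural to locate the interface roughly and then aim the remaining rays at it. The question is whether such a strategy improves the order of the error, and if so by how much.

The model is
$$Y_i=Xf(L_i)+\epsilon_i,\qquad Xf(L)=\int_L f,\qquad i=1,\dots,n,\tag{1.1}$$
where the $L_i$ are lines in $\mathbb R^d$, $d\ge2$, and the errors are independent $N(0,\sigma^2)$. The loss is $\int(\hat f-f)^2$.

Scans fixed in advance are well understood. For planar images of smoothness $\alpha$ without edges, the rate is $n^{-2\alpha/(2\alpha+3)}$ (see Korostelev and Tsybakov, 1993). For piecewise $C^2$ images with $C^2$ edges, Candès and Donoho (2002) showed that the optimal rate is essentially $n^{-2/5}$, and Guo and Labate (2013) obtained $n^{-1/3}$ in three dimensions. Both papers work with white noise, whose level corresponds to $n^{-1/2}$. Goldenshluger and Spokoiny (2006) treat convex edges.

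Many adaptive scans have been proposed. They rely on information gain (Dabravolski et al., 2014), Bayesian design (Burger et al., 2021; Helin et al., 2022), reinforcement learning (Wang et al., 2026) or alignment of beams with edges (Dinh et al., 2026). Their gains are demonstrated numerically. To our knowledge, it has remained open whether any adaptive scan improves the Candès–Donoho exponent, and what the best exponent is.

Related problems point in both directions. Adaptivity helps little in minimax estimation of sparse vectors (Arias-Castro et al., 2013). It does help when an edge is sampled directly (Korostelev, 1999; Hall and Molchanov, 2003; Castro et al., 2005). For the inverse of a monotone regression function, Tang et al. (2013) repeat one nonparametric estimator on a shrinking sampling region and obtain the recursion $\gamma\mapsto(1+\gamma)/3$ for the exponent. We use the same device of repetition.

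These positive results depend on observations that can be confined to a neighborhood of the target. A ray cannot be so confined: it crosses the whole unknown image and may meet the edge many times. In addition, the height of the jump may vanish, and then a pilot scan cannot locate the edge at all. The procedure developed here handles both difficulties, and a matching lower bound shows that its exponent is optimal for each number of stages.

Section 2 describes the procedure and states the main results. Section 3 compares plans with different numbers of stages, Section 4 treats photon counts, and Section 5 contains closing remarks. Complete proofs are in the Appendix.

## 2. Multistage Adaptive Procedures

Write $B(x,r)$ for a closed ball and $|E|$ for Lebesgue measure. The Hölder norm $\|\cdot\|_\alpha$ bounds the derivatives up to order $j=\lceil\alpha\rceil-1$ and the $(\alpha-j)$-Hölder seminorm of the $j$th derivative. Fix $\alpha>0$, $\beta>1$ and $M\ge1$, and put $b=\min(\beta,2)$. The class $\mathcal F$ consists of the images that satisfy the following condition.

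**Assumption A.** We have $f=u_+1\{G>0\}+u_-1\{G\le0\}$. The *branches* $u_\pm$ are supported in $B(0,1)$ and satisfy $\|u_\pm\|_\alpha\le M$. On $B(0,4)$, $\|G\|_\beta\le M$ and $|G|+|\nabla G|\ge1/M$.

The edge $\{G=0\}$ may have several components and flat parts. No lower bound is placed on the jump $|u_+-u_-|$. For each image we fix one representing triple $(u_+,u_-,G)$.

A *$K$-stage plan* takes at most $n$ measurements in $K$ batches. The size and the lines of a batch may depend on earlier batches and on independent randomization. Let
$$\mathcal E_{n,K}=\inf\ \sup_{f\in\mathcal F}\ E\int(\hat f-f)^2,$$
where the infimum is over $K$-stage plans and estimators. Let $\mathcal E_{n,\infty}$ be the same quantity with no limit on the number of stages. Constants in $\lesssim$, $\gtrsim$ and $\asymp$ depend only on $d,\alpha,\beta,M,\sigma$, and in the lower bounds also on $K$.

### 2.1 The One-Stage Procedure

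The basic ingredient is a distribution of rays fitted to a thin box. A *box of aspect ratio $s\in[1/n,1]$* is a set
$$\{|x_2|\le sa,\ \ |x_i|\le a\text{ for }i\ne2\}$$
in a Euclidean coordinate system whose origin lies in $B(0,2)$. Here $a\le C_1$, with $C_1\ge1$ a constant fixed in Section 2.2.

Write $x''=(x_3,\dots,x_d)$. Let $(\theta,t,x'')$, with $0\le\theta<\pi$, denote the line $x_1\cos\theta+x_2\sin\theta=t$ in the plane where $x''$ is fixed. Put $w(\theta)=|\cos\theta|+s|\sin\theta|$. The line meets the box exactly when $|t|\le aw(\theta)$ and $x''\in[-a,a]^{d-2}$.

The *box design* draws $(\theta,t,x'')$ from the density $p\propto w(\theta)^{-2}$ on this set. Independently, it draws a shift $\tau$ with density $1/(J|\tau|)$ on $n^{-d-4}\le|\tau|\le2C_1+3$, where $J\asymp\log n$. It then measures along $L=(\theta,t+\tau,x'')$. To a smooth function $\varphi$ we attach the weight
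$$\omega_\varphi=\frac{J\,\operatorname{sign}(\tau)}{2\pi^2\,p(\theta,t,x'')}\ \partial_tX\varphi(\theta,t,x'').\tag{2.1}$$
The random shift carries out the Hilbert transform in the Radon inversion formula. As a result, $\omega_\varphi Y$ is nearly unbiased for $\int f\varphi$ when $\varphi$ is supported in the box, whatever the image does elsewhere (Lemma 1).

A *cover* $\mathcal C$ is a finite list of boxes with associated cutoff functions $\chi_j$. There are $d$ *global covers*. The $i$th consists of the single box $[-1,1]^d$, with $s=1$, $\chi=1$, and the $i$th coordinate axis as its second axis. A *scan* based on several covers generates each ray independently by choosing a cover uniformly, then one of its boxes uniformly, and then applying the box design.

Fix a smooth even function $\psi$ with $1_{[-1/2,1/2]}\le\psi\le1_{[-1,1]}$. Let $\mathcal T$ be the family of test functions
$$\Phi(x)=\psi(|x-z|/\ell')\,\psi(P(x)/h').\tag{2.2}$$
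Here $z\in B(0,2)\cap n^{-2}\mathbb Z^d$, the numbers $\ell',h'\in[n^{-2},1]$ are powers of two, and $P$ is a polynomial of degree less than $\beta$ with coefficients in $[-n,n]\cap n^{-2}\mathbb Z$. The size of $\mathcal T$ is polynomial in $n$.

For a pair $(\Phi,\mathcal C)$, put $\Omega=\omega_{\chi_j\Phi}/\pi_j$ if the $j$th box of $\mathcal C$ is drawn, where $\pi_j$ is the probability of that event. Put $\Omega=0$ if another cover is drawn. The linear functional $\Lambda(f)=E[\Omega\,Xf(L)]$ and the number $V=E\Omega^2$ are determined by the scan.

From $N$ rays, compute the median-of-means estimate $\hat\Lambda$ of $\Lambda(f)$ (Nemirovsky and Yudin, 1983). That is, split the products $\Omega_iY_i$ into $\lceil C\log n\rceil$ equal groups and take the median of the group averages. Define the confidence set
$$\mathcal S=\Big\{f'\in\mathcal F:\ |\hat\Lambda-\Lambda(f')|\le C_2\sqrt{V\log n/N}+n^{-d-2}\ \text{ for all }(\Phi,\mathcal C)\Big\}.\tag{2.3}$$
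The constants $C$ and $C_2$ are taken sufficiently large. The one-stage procedure scans with the global covers and returns a member of $\mathcal S$.

### 2.2 Adaptive Multistage Procedures

Suppose a pilot image with edge $\hat\Gamma=\{\hat G=0\}$ is available. For each power of two $s\in[1/n,1]$ we form a *local cover*.

Put $r=s^{1/(b-1)}$ and choose a maximal $r$-separated set $\{z_j\}$ in $\hat\Gamma\cap B(0,2)$. The $j$th box has center $z_j$, aspect ratio $s$, size $a=C_1r$, and second axis along $\nabla\hat G(z_j)$. Since $r^b=sr$, Taylor's formula allows us to fix $C_1$ so that this box contains
$$\{x\in B(0,1):\ |x-z_j|\le4r,\ \operatorname{dist}(x,\hat\Gamma)\le sr\}.$$
With $\psi_j(x)=\psi(|x-z_j|/(4r))$, take $\chi_j=\psi_j\prod_{i<j}(1-\psi_i)$. These cutoffs have bounded overlap, and their derivatives of order $i\le2$ are $O(r^{-i})$. They sum to one at all points of $B(0,1)$ within distance $r$ of $\hat\Gamma$. Empty covers are omitted.

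The $K$-stage procedure is as follows.

1. Allocate $N=\lfloor n/K\rfloor$ rays to each stage.
2. At stage one, scan with the global covers.
3. At stage $k\ge2$, scan with the global covers and all local covers of $\hat f_{k-1}$.
4. After stage $k$, form the set (2.3) from the data of that stage and call it $\mathcal S_k$. Choose $\hat f_k\in\mathcal S_k$, or put $\hat f_k=0$ if no member is found.
5. Report $\hat f_K$.

*Remark 2.1.* Every aspect ratio receives a share of the budget. The plan therefore does not need to know which parts of the pilot edge are accurate.

### 2.3 Asymptotic Properties of Multistage Estimators

Put $\rho=2-2/b$ and define
$$\gamma_0=0,\qquad\gamma_k=\frac{\beta\,(1+\rho\gamma_{k-1})}{2\beta+d-1}.\tag{2.4}$$
Then $\gamma_k=\gamma_\infty(1-q^k)$, where $q=\rho\beta/(2\beta+d-1)<1/2$ and
$$\gamma_\infty=\Big(\frac2b+\frac{d-1}\beta\Big)^{-1}=\begin{cases}\beta/(d+1),&1<\beta\le2,\\[2pt] \beta/(\beta+d-1),&\beta\ge2.\end{cases}$$
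For $K\in\{1,2,\dots,\infty\}$, let
$$\kappa_K=\min\Big\{\frac{2\alpha}{2\alpha+d+1},\ \gamma_K\Big\}.$$

**Proposition 1.** *For all large $n$ and all $1\le K\le\lceil\log_2\log n\rceil$, the procedure of Section 2.2 satisfies*
$$\sup_{f\in\mathcal F}E\int(\hat f_K-f)^2\lesssim n^{-\kappa_K}(\log n)^7.$$
*When $K=\lceil\log_2\log n\rceil$, the same bound holds with $\kappa_\infty$ in place of $\kappa_K$.*

**Proposition 2.** *Suppose $M$ exceeds a constant depending only on $d,\alpha,\beta$. For each fixed $K\in\{1,2,\dots,\infty\}$ and all large $n$,*
$$\mathcal E_{n,K}\gtrsim(n\log^3n)^{-\kappa_K}.$$

Thus $\mathcal E_{n,K}=n^{-\kappa_K}$ up to logarithmic factors, both for every fixed $K$ and for fully sequential scans.

*Remark 2.2.* The recursion has a simple interpretation. Once the edge is known to within $h$, the informative rays can be confined to a set of measure about $h^\rho$. The next stage then has effective sample size $nh^{-\rho}$.

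*Remark 2.3.* For $\beta\ge2$, $n^{-\gamma_\infty}$ is the minimax rate for estimating a set with $C^\beta$ boundary from $n$ noisy pixels at random locations (Korostelev and Tsybakov, 1993). For large $\alpha$, adaptive tomography therefore matches passive direct observation. For $\beta<2$ it does not.

### 2.4 Implementation Issues

The procedure requires $\alpha,\beta,M$ and an upper bound on $\sigma$. To make Step 4 measurable, take the first member of $\mathcal S_k$ in a fixed countable $L^1$-dense subset of $\mathcal F$. The finitely many functionals $\Lambda$ are $L^1$-continuous. Hence such a member exists whenever $f$ satisfies the inequalities in (2.3) without the term $n^{-d-2}$.

Normality plays a small role. Proposition 1 uses only that the responses are independent draws given their rays, with mean $Xf(L)$ and bounded variance. Proposition 2 uses only that the Kullback–Leibler divergence between the response laws under $f$ and $f'$ is $O((Xf(L)-Xf'(L))^2)$.

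## 3. Performance of the Adaptive Procedures

Table 1 evaluates the exponents in several cases.

**Table 1.** Minimax exponents $\kappa_K$.

| $d$ | $\alpha$ | $\beta$ | $K=1$ | $K=2$ | $K=3$ | Sequential |
|---|---|---|---|---|---|---|
| 2 | 2 | 2 | 2/5 | 14/25 | 4/7 | 4/7 |
| 2 | $\ge3$ | 2 | 2/5 | 14/25 | 78/125 | 2/3 |
| 2 | 2 | 3/2 | 3/8 | 15/32 | 63/128 | 1/2 |
| 2 | 1 | 2 | 2/5 | 2/5 | 2/5 | 2/5 |
| 3 | 2 | 2 | 1/3 | 4/9 | 13/27 | 1/2 |

The one-stage entries in the first and last rows agree with Candès and Donoho (2002) and Guo and Labate (2013). Adaptivity improves the exponent exactly when $\gamma_1<2\alpha/(2\alpha+d+1)$, that is, when
$$\alpha>\frac{\beta(d+1)}{2(\beta+d-1)}.$$
This always holds if $\alpha\ge\beta$.

A fixed number of stages attains the sequential exponent exactly when $2\alpha/(2\alpha+d+1)<\gamma_\infty$. For $\alpha=\beta=2$, three stages are necessary and sufficient in the plane. In three dimensions no fixed number suffices, but $O(\log\log n)$ stages do.

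## 4. An Application to Photon-Limited Scanning

Under the Beer–Lambert law, a photon sent along $L$ is detected with probability $p_L=p_0e^{-Xf(L)}$. Let $0<p_0\le e^{-2M}/2$ be known. Since $|Xf|\le2M$, the probabilities $p_L$ stay in a compact subinterval of $(0,1)$.

Count each photon as one measurement. The Bernoulli laws satisfy the divergence condition of Section 2.4, so Proposition 2 applies with $n$ equal to the number of photons.

For the upper bound, send photons along each ray until the first detection, as in the time-stamp scheme of Zhu and Pang (2018). If $T$ photons are needed, record $Y=\log p_0+\sum_{1\le j<T}1/j$. Then
$$EY=\log p_0+\sum_{j\ge1}(1-p_L)^j/j=Xf(L),$$
and $Y$ has bounded variance. Proposition 1 therefore applies. The $n$ rays use $O(n)$ photons except on an event of exponentially small probability, on which the scan may be stopped.

The optimal sequential error under a hard budget of $n$ photons is thus $n^{-\kappa_\infty}$, up to logarithmic factors. For $d=\alpha=\beta=2$, and again up to such factors, a scan fixed in advance needs at least $\delta^{-5/2}$ photons to reach squared error $\delta$. The best adaptive scan needs $\delta^{-7/4}$.

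## 5. Discussion and Concluding Remarks

Adaptive acquisition lowers the error due to edges by a power of the budget, and leaves the rate for the smooth pieces unchanged. The balance between these two errors determines how many stages are useful.

The logarithmic factors in the two propositions do not match. Step 4 is a search over a nonconvex class, and we make no claim about its running time. We have also assumed known smoothness and individually steerable rays. A scanner that must acquire whole projections obeys the lower bounds but need not attain the upper bounds.

## Appendix A. Proofs

### A.1 Proof of Proposition 1

We use two consequences of Assumption A on $B(0,3)$. If $|G(x)|$ is below a small constant, then $|\nabla G(x)|\ge1/(2M)$ and $\operatorname{dist}(x,\{G=0\})\lesssim|G(x)|$. Also, $|\{|G|\le h\}|\lesssim h$. Both follow because $G$ has a directional derivative bounded away from zero on a ball of fixed radius around any such point. By the second fact and a volume comparison, a local cover has $O(r^{1-d})$ boxes.

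#### Accuracy of the linear estimates

**Lemma 1.** *Let $\varphi$ be smooth and supported in a box, and use the design and coordinates of that box.*

*(a) For $f\in\mathcal F$, $\ |E[\omega_\varphi Xf(L)]-\int f\varphi|\lesssim n^{-d-4}\|\nabla^2\varphi\|_{L^1}$.*

*(b) Let $1/n\le h\le1$. Suppose that $|\partial_1\varphi|+s|\partial_2\varphi|\lesssim s/h$, and that every line parallel to the second axis meets $\operatorname{supp}\varphi$ in length $O(h)$. Then*
$$E\omega_\varphi^2\lesssim a^{d-1}s^2h^{-1}|\operatorname{supp}\varphi|\log^3n.$$

*Proof.* (a) Apply the planar Radon inversion formula (Natterer, 1986, Chapter II) to $\varphi$ in each plane of fixed $x''$, and integrate against $f$. This gives
$$\int f\varphi=\frac1{2\pi^2}\int dx''\int_0^\pi d\theta\ \ \mathrm{p.v.}\!\int\frac{d\tau}{\tau}\int Xf(\theta,t+\tau,x'')\,\partial_tX\varphi(\theta,t,x'')\,dt.$$
By (2.1), $E[\omega_\varphi Xf(L)]$ is the same integral restricted to $n^{-d-4}\le|\tau|\le2C_1+3$. For larger $|\tau|$, the shifted line misses $B(0,1)$. For smaller $|\tau|$, use the fact that the innermost integral is Lipschitz in $\tau$ with constant $2M\int|\partial_t^2X\varphi|\,dt$. The integral of this constant over $x''$ and $\theta$ is $O(\|\nabla^2\varphi\|_{L^1})$.

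(b) We have $1/p=w(\theta)^2(2a)^{d-1}\int_0^\pi w^{-1}\lesssim w(\theta)^2a^{d-1}\log n$. Put $E_0=\operatorname{supp}\varphi$. The identities $X\partial_1\varphi=\cos\theta\,\partial_tX\varphi$ and $X\partial_2\varphi=\sin\theta\,\partial_tX\varphi$ give $w|\partial_tX\varphi|\lesssim(s/h)X1_{E_0}$. Hence
$$E\omega_\varphi^2\lesssim a^{d-1}(s/h)^2\log^3n\iiint(X1_{E_0})^2\,dt\,d\theta\,dx''.$$
For a planar section $E_1$ of $E_0$, polar coordinates give
$$\iint(X1_{E_1})^2\,dt\,d\theta=\int_{E_1}\int_{E_1}\frac{dy\,dx}{|x-y|}.$$
By rearrangement along the second axis, the inner integral is at most the integral of $1/|y|$ over a centered rectangle with sides $O(1)$ and $O(h)$. This is $O(h\log n)$. Integrating over $x$ and $x''$ proves (b). ∎

Given the earlier stages, the products $\Omega_iY_i$ of a stage are i.i.d. with mean $\Lambda(f)$ and variance at most $(4M^2+\sigma^2)V$. Apply Chebyshev's inequality to each group, Hoeffding's inequality to the number of inaccurate groups, and a union bound. For suitable $C$ and $C_2$, with probability at least $1-1/n$, the true image satisfies the inequalities (2.3) at every stage without the term $n^{-d-2}$.

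The loss is bounded, so we may work on this event from now on. On it, $\hat f_k\in\mathcal S_k$ for all $k$. Put
$$m=n/\log^6n,\qquad\lambda_*=m^{-1/(2\alpha+d+1)}.$$
For $f'\in\mathcal S_k$, with triple $(u'_+,u'_-,G')$, write $\Delta=f-f'$.

Say that a cover *resolves $\Phi$ at width $h$* if $\sum_j\chi_j\Phi=\Phi$ and each $\varphi=\chi_j\Phi$ is supported in its box, satisfies the hypotheses of Lemma 1(b), and has $|\nabla^2\varphi|\lesssim n^2$. Since $1/\pi_j\lesssim a^{1-d}\log n$ and the overlap is bounded, Lemma 1 then gives
$$V\lesssim s^2h^{-1}|\operatorname{supp}\Phi|\log^4n,\qquad\Lambda(f)-\Lambda(f')=\int\Delta\Phi+O(n^{-d-2}).$$
Moreover, $\log^5n/N=o(1/m)$. Consequently, if a cover of stage $k$ with aspect ratio $s$ resolves $\Phi\in\mathcal T$ at width $h$, then
$$\Big|\int\Delta\Phi\Big|\le o(1)\,s\sqrt{\frac{|\operatorname{supp}\Phi|}{mh}}+O(n^{-d-2}).\tag{A.1}$$
This bound is uniform in $f$, $f'$, $\Phi$, $k$ and $K$.

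#### Regions without edges

**Lemma 2.** *Given $\varepsilon>0$ and integers $j,D$, there is $c>0$ with the following property. Suppose $g$ is a function on $[-1,1]^j$ with $\sup|g|\ge B>0$, and $g$ is uniformly within $cB$ of a polynomial of degree at most $D$. Then every subcube of side $\varepsilon$ contains a cube of side $c$ on which $g$ has constant sign and $|g|\ge cB$.*

*Proof.* Call the polynomial $p$. For $c\le1/2$ we have $\sup|p|\ge B/2$. By equivalence of norms on polynomials, the maximum of $|p|$ on any subcube of side $\varepsilon$ is at least $c'\sup|p|$, and $|\nabla p|\le C\sup|p|$. Thus $|p|\ge c'B/4$ on a cube of fixed side inside that subcube. Take $c$ smaller than this side and than $c'/8$. ∎

We now fix a large constant $A$, and afterwards a small constant $\lambda_0$. The constants obtained from Lemma 2 below depend on neither.

**Lemma 3.** *Let $f'\in\mathcal S_k$ and $\lambda_*\le\lambda\le\lambda_0$. Let $g$ be a branch of $f$ minus a branch of $f'$. If $\Delta=g$ on a ball of radius $\lambda/(16M)$ contained in $B(x,9M\lambda)$, then $|g(x)|\le A\lambda^\alpha$.*

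*Proof.* On the cube of half-side $9M\lambda$ around $x$, the function $g$ is within $O(\lambda^\alpha)$ of its Taylor polynomial. Suppose $|g(x)|>A\lambda^\alpha$. For large $A$, Lemma 2 yields a ball of radius $\asymp\lambda$ on which $\Delta$ has constant sign and $|\Delta|\gtrsim\lambda^\alpha$. This ball lies in $B(0,1)$, because $\Delta$ vanishes elsewhere.

The ball supports a function (2.2) with $P(x)=x_1-z_1$ and $\ell'=h'\asymp\lambda$. A global cover resolves this function at width $\lambda$. Now (A.1) gives $m\lambda^{2\alpha+d+1}=o(1)$, contrary to $\lambda\ge\lambda_*$. ∎

#### Location of the edge

The accuracy with which an edge can be located depends on its jump. We index jumps of order $\lambda^\alpha$ by $\lambda\in[\lambda_*,1]$. Put
$$S(h)=\max(h^{1-1/b},\,h/\lambda).$$
Define $h_k=h_k(\lambda)$ by $h_0=\lambda$ and
$$m\lambda^{2\alpha}h_k^2\min(h_k^{1/\beta},\lambda)^{d-1}=S(h_{k-1})^2.\tag{A.2}$$

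**Lemma 4.** *The sequence $h_k$ is nonincreasing, and $h_k\ge1/m$. If $h_k\le h\le\lambda$ and $H=\max(h,h_{k-1})$, then*
$$m\lambda^{2\alpha}h^2\min(h^{1/\beta},\lambda)^{d-1}\ge S(H)^2.\tag{A.3}$$
*Moreover, $\lambda^{2\alpha}h_k(\lambda)\le m^{-\kappa_k}$.*

*Proof.* Since $S(\lambda)=1$ and $m\lambda^{2\alpha+d+1}\ge1$, we have $h_1\le h_0$. The map $h_{k-1}\mapsto h_k$ is increasing, so the sequence is nonincreasing. From $mh_k^2\ge S(h_{k-1})^2\ge h_{k-1}$ we get $h_k\ge1/m$ by induction.

Inequality (A.3) is immediate for $h\le h_{k-1}$. It extends to larger $h$ because $S(h)/h$ is nonincreasing.

For the last assertion, put $Z=S(h_{k-1})^2/(m\lambda^{2\alpha})$, so that
$$h_k=\max\{Z^{\beta/(2\beta+d-1)},\ (Z\lambda^{1-d})^{1/2}\}.$$
By induction, $\log h_k$ is a convex function of $\log\lambda$. Hence $\lambda^{2\alpha}h_k(\lambda)$ is largest at an endpoint of $[\lambda_*,1]$. At $\lambda=1$ it equals $m^{-\gamma_k}$, by (2.4). At $\lambda=\lambda_*$ it is at most $\lambda_*^{2\alpha}=m^{-2\alpha/(2\alpha+d+1)}$. ∎

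We next straighten the edge. Let $x_0\in B(0,1)$ satisfy $|G(x_0)|\le h\le\lambda\le\lambda_0$. Let $P$ be the Taylor polynomial of $G$ at $x_0$, of degree $\lceil\beta\rceil-1$. Let $y\in\mathbb R^{d-1}$ be the orthogonal projection of $x-x_0$ on $\nabla G(x_0)^\perp$, and let $t=P(x)$. By the inverse function theorem, $x\mapsto(y,t)$ is a diffeomorphism on a ball of fixed radius around $x_0$. Its inverse $\Psi$ has uniformly bounded derivatives of each order.

Define
$$\ell(h)=\min\{(h/A)^{1/\beta},\lambda\},\qquad Q_h=\Psi\big([-\ell(h),\ell(h)]^{d-1}\times[-h,h]\big).$$
For small $\lambda_0$ we have $h\le\ell(h)$. Thus $Q_h$ contains $x_0$ and has diameter $O(\ell(h))$, and
$$|G-P|\le Ch/A\quad\text{on }Q_h,\tag{A.4}$$
with $C$ independent of $A$.

**Lemma 5.** *Let $1\le k\le K$, $\lambda_*\le\lambda\le\lambda_0$ and $h_k(\lambda)\le h\le\lambda$. Suppose $|G(x_0)|\le h$ and $|u_+(x_0)-u_-(x_0)|\ge A\lambda^\alpha$. Then every $f'\in\mathcal S_k$ satisfies*
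$$|G'(\Psi(y,0))|\le\frac h{10M^2}\qquad\text{for all }y\in[-\ell(h),\ell(h)]^{d-1}.$$

*Proof.* We use induction on $k$. Suppose the conclusion fails, and write $\ell=\ell(h)$. We construct a test function that separates $f$ from $f'$, show that stage $k$ resolves it, and then contradict (A.1).

*Step 1: a separating test function.* On $[-\ell,\ell]^{d-1}$, the function $G'(\Psi(y,0))$ is within $Ch/A$ of a polynomial. After rescaling, Lemma 2 gives a cube $I$ of side $c_1\ell$ on which its absolute value is at least $c_1h$. Since $G'\circ\Psi$ is Lipschitz, $G'$ has no zero on $\Psi(I\times[-c_2h,c_2h])$ for some $c_2\in(0,1)$. On this set $f'$ equals a single branch, say $u'$.

One of $u_+-u'$ and $u_--u'$ has absolute value at least $A\lambda^\alpha/2$ at $x_0$. Suppose it is the first; the other case uses negative $t$. By (A.4), for large $A$ we have $\Delta=u_+-u'$ on $\Psi(I\times[c_2h/2,c_2h])$.

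On $\Psi^{-1}(Q_h)$, the function $(u_+-u')\circ\Psi$ is within $C\lambda^\alpha$ of a polynomial, with $C$ independent of $A$. Rescale this rectangle to $[-1,1]^d$ and apply Lemma 2 again. We find that $\Delta$ has constant sign and $|\Delta|\gtrsim\lambda^\alpha$ on a set
$$\{x:\ |x-z|\le c_3\ell,\ |P(x)-P(z)|\le c_3h\}\subset Q_h\cap B(0,1).$$

Round $z$ and the coefficients of $P-P(z)$ to the grid in (2.2). The resulting changes in $z$, in the polynomial and in its gradient are $O(n^{-2})=o(h)$. We obtain $\Phi\in\mathcal T$ supported in the displayed set, with $\ell'\asymp\ell$ and $h'\asymp h$, such that
$$|\operatorname{supp}\Phi|\lesssim\ell^{d-1}h,\qquad\Big|\int\Delta\Phi\Big|\gtrsim\lambda^\alpha\ell^{d-1}h.\tag{A.5}$$

*Step 2: a resolving cover.* Put $H=\max(h,h_{k-1})$. We claim that a cover with aspect ratio $s\lesssim S(H)$ resolves $\Phi$ at width $h$.

First, $\nabla P$ varies by $O(\lambda_0)$ on $B(z,c_3\ell)$. Suppose a unit vector $e$ satisfies
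$$|e\cdot\nabla P|\ge|\nabla P|/\sqrt d\quad\text{at some point of }\operatorname{supp}\Phi.\tag{A.6}$$
Then $|e\cdot\nabla P|\gtrsim1$ on the whole ball, so every line parallel to $e$ meets $\operatorname{supp}\Phi$ in length $O(h)$.

Let $s_0<1$ be a small constant. If $S(H)>s_0$, take a global cover whose second axis satisfies (A.6). It resolves $\Phi$, because $|\nabla\Phi|\lesssim1/h$ and $|\nabla^2\Phi|\lesssim h^{-2}$. This case includes $k=1$, where $H=\lambda$ and $S(H)=1$.

Now let $S(H)\le s_0$, so that $k\ge2$. Let $\hat G$ define the edge $\hat\Gamma$ of $\hat f_{k-1}$. The induction hypothesis at width $H$ gives $|\hat G(\Psi(y,0))|\le H$ on $[-\ell(H),\ell(H)]^{d-1}$. It follows that
$$\operatorname{dist}(x,\hat\Gamma)\lesssim H\qquad\text{for }x\in Q_H\supset Q_h.\tag{A.7}$$

Take one-sided difference quotients in $y$ with step $\bar\ell=\min\{(H/A)^{1/b},\lambda\}\le\ell(H)$. Since $\nabla(\hat G\circ\Psi)$ is $(b-1)$-Hölder, we obtain
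$$|\nabla_y(\hat G\circ\Psi)|\lesssim H/\bar\ell+\bar\ell^{\,b-1}+H^{b-1}\lesssim S(H)\quad\text{on }\Psi^{-1}(Q_H).$$
The vectors $\partial\Psi/\partial y_i$ form a uniformly well-conditioned basis of $(\nabla P)^\perp$, and both $|\nabla P|$ and $|\nabla\hat G|$ are of order one. Hence on $Q_H$ the lines spanned by $\nabla P$ and $\nabla\hat G$ make an angle $O(S(H))$.

Choose the local cover with $C_*S(H)\le s<2C_*S(H)$, where $C_*$ is a large constant and $s_0$ is chosen afterwards. Then $1/n\le s\le1$ and $sr=s^{b/(b-1)}\ge C_*H$. By (A.7), the pieces $\chi_j\Phi$ sum to $\Phi$ and are supported in their boxes.

On the support of $\chi_j\Phi$ we have $|\nabla\hat G-\nabla\hat G(z_j)|\lesssim r^{b-1}=s$. There, $\nabla P$ therefore makes an angle $O(s)$ with the second axis of the $j$th box. For small $s_0$, this axis satisfies (A.6). In the coordinates of the box,
$$|\partial_1(\chi_j\Phi)|\lesssim\frac1r+\frac1\ell+\frac sh\lesssim\frac sh,\qquad|\partial_2(\chi_j\Phi)|\lesssim\frac1h,\qquad|\nabla^2(\chi_j\Phi)|\lesssim h^{-2}\le n^2.$$
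Here we used $sr\ge h$ and $h/\ell\lesssim S(h)\le S(H)$. This proves the claim.

*Step 3: the contradiction.* Insert (A.5) in (A.1). The term $O(n^{-d-2})$ is negligible, since $\lambda^\alpha$, $\ell$ and $h$ are all at least $1/n$. We obtain
$$m\lambda^{2\alpha}h^2\ell^{d-1}=o\big(S(H)^2\big).$$
Since $\ell\asymp\min(h^{1/\beta},\lambda)$, this contradicts (A.3) for large $n$. None of the constants depends on $k$. ∎

#### The integrated error

**Lemma 6.** *Let $f'\in\mathcal S_K$ and $\lambda_*\le\lambda\le\lambda_0$. Then $|\{|\Delta|>2A\lambda^\alpha\}|\lesssim h_K(\lambda)$.*

*Proof.* The two edges are null sets. Take $x$ off both edges with $|\Delta(x)|>2A\lambda^\alpha$. It suffices to show that $|G(x)|<h_K(\lambda)$. The four sign patterns are treated alike, so assume $G(x)>0$ and $G'(x)>0$.

By Lemma 3, the set $\{G>0,\ G'>0\}$ contains no ball of radius $\lambda/(16M)$ inside $B(x,9M\lambda)$. If $G(x)\le\lambda$, then $|\nabla G(x)|\ge1/(2M)$, and we write $\nu$ for the direction of this gradient. Define $\nu'$ likewise if $G'(x)\le\lambda$.

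Suppose some unit vector $e$ has inner product at least $1/4$ with each of $\nu,\nu'$ that is defined. Then the ball of radius $\lambda/(16M)$ around $x+\lambda e/(2M)$ lies in $\{G>0,\ G'>0\}$. For a function exceeding $\lambda$ at $x$, this follows from the Lipschitz bound. Otherwise it follows from linearization, whose error $O(\lambda^b)$ is negligible for small $\lambda_0$.

So no such $e$ exists. Hence both directions are defined and $|\nu+\nu'|<1/2$. That is,
$$G(x)\le\lambda,\qquad G'(x)\le\lambda,\qquad\nu\cdot\nu'<-7/8.$$
Linearization now shows that $G<0<G'$ on $B(x-8M\lambda\nu,\lambda)$. Lemma 3 gives $|u_-(x)-u'_+(x)|\le A\lambda^\alpha$. Since $\Delta(x)=u_+(x)-u'_+(x)$, we conclude that $|u_+(x)-u_-(x)|\ge A\lambda^\alpha$.

Suppose $h=G(x)\ge h_K(\lambda)$, and apply Lemma 5 with $x_0=x$. The point $\Psi(0,0)$ equals $x-\zeta\nu$ with $h/(2M)\le\zeta\lesssim h$. Along the segment from $x$ to this point, $G'$ increases at rate at least $1/(4M)$. Thus $G'(\Psi(0,0))\ge h/(8M^2)$, contradicting Lemma 5. ∎

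The function $\Delta$ is bounded and supported in $B(0,1)$. Sum over the values $\lambda=2^j\lambda_*\le\lambda_0$, $j\ge0$, and use Lemmas 6 and 4:
$$\int\Delta^2\lesssim\lambda_*^{2\alpha}+\sum_\lambda\lambda^{2\alpha}h_K(\lambda)\lesssim m^{-\kappa_K}\log n.$$
Since $\kappa_K<1$, this proves the first assertion of Proposition 1. If $K=\lceil\log_2\log n\rceil$, then $\kappa_\infty-\kappa_K\le2^{-K}\le1/\log n$, which gives the second. ∎

### A.2 Proof of Proposition 2

Put $\bar n=n\log^3n$. We prove the lower bound $\bar n^{-\gamma_K}$ for finite $K$. We then prove the bounds $\bar n^{-\gamma_\infty}$ and $\bar n^{-2\alpha/(2\alpha+d+1)}$ for all sequential plans. Together these give the proposition.

The prior has one level of perturbations for each stage. Nested constructions of this kind also appear in batched optimization (Duchi et al., 2018).

#### The prior

Write $x=(y,x_d)$. Fix a smooth $u$ with $1_{B(0,1/2)}\le u\le1_{B(0,1)}$, and consider the images $f=u\,1\{x_d>g(y)\}$. Let $\phi:\mathbb R^{d-1}\to[0,1]$ be smooth, supported in $(-\frac12,\frac12)^{d-1}$, and equal to one on $[-\frac14,\frac14]^{d-1}$. All random coefficients below are independent and uniform on $[-1,1]$, and $\varepsilon$ is a small constant.

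The base surface is $g_{-1}(y)=|y|^2/16$ when $\beta\ge2$. When $1<\beta<2$, it is the random function
$$g_{-1}(y)=\varepsilon\sum_{j\ge0}2^{-j\beta}\sum_{i\in\mathbb Z^{d-1}}\upsilon_{j,i}\,\phi\big((2^jy-i)/2\big).\tag{A.8}$$
Splitting the sum for $\nabla g_{-1}(y)-\nabla g_{-1}(y')$ at $2^{-j}\asymp|y-y'|$ shows that $\|g_{-1}\|_\beta=O(\varepsilon)$ in this case.

For $0\le k\le K$, put $\ell_k=\bar n^{-\gamma_k/\beta}/(4d)$ and $\eta_k=\varepsilon\ell_k^\beta$. By (2.4),
$$\ell_k^{d-1}\eta_k^2\eta_{k-1}^{-\rho}\asymp1/\bar n\qquad(1\le k\le K).\tag{A.9}$$

Let $\mathcal I_0$ consist of the cube $I_0\subset\mathbb R^{d-1}$ of side $\ell_0$ centered at the origin. For each cube of $\mathcal I_{k-1}$, pack the concentric cube of half the side with disjoint cubes of side $\ell_k$. Use the same number, of order $(\ell_{k-1}/\ell_k)^{d-1}$, in each. These *children* form $\mathcal I_k$, which has $\asymp\ell_k^{1-d}$ members.

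Writing $y_I$ for the center of $I$, define
$$g_k(y)=g_{k-1}(y)+\eta_k\sum_{I\in\mathcal I_k}\phi\Big(\frac{y-y_I}{\ell_k}\Big)\Big(\xi_I+\xi_I'\cdot\frac{y-y_I}{\ell_k}\Big),\qquad g=g_K.$$
We call $\xi_I\in[-1,1]$ the *offset* and $\xi'_I\in[-1,1]^{d-1}$ the *tilt* of $I$.

For small $\varepsilon$ and all values of the coefficients, each $g_k$ is 1-Lipschitz on $|y|\le4$, and its graph over $I_0$ lies in $B(0,1/2)$. If $\beta\ge2$, its Hessian is at least $1/16$ times the identity. The images belong to $\mathcal F$ when $M$ is large.

#### The information in one ray

Call a line *steep* if it is vertical or its slope exceeds 2. Over $I_0$, a steep line spends length $O(\eta)$ within vertical distance $\eta$ of a 1-Lipschitz graph. For any other line that passes over $I_0$, the relevant part can be written as
$$y(\zeta)=y_0+\zeta e,\qquad x_d=t_0+t_1\zeta,\qquad|\zeta|\le1,$$
with $y_0\in I_0$, $|e|=1$ and $|t_1|\le2$. Put $F_j(\zeta)=g_j(y(\zeta))-t_0-t_1\zeta$.

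**Lemma 7.** *Fix $j\ge-1$ and $\eta\ge1/n$. With prior probability $1-o(1)$, every such line satisfies*
$$|\{\zeta:|F_j(\zeta)|\le\eta\}|\lesssim\eta^{1/b}\log n.$$

*Proof.* We may assume $\eta\le1$. For $\beta\ge2$, the bound follows from $F_j''\ge1/16$.

For $\beta<2$ we use a moment argument of the kind used for local times (Berman, 1973). Condition on the offsets and tilts, and fix a line. Given distinct points $\zeta_1,\dots,\zeta_p$, let $\delta_i=\min(1,\min_{l<i}|\zeta_i-\zeta_l|)$, with $\delta_1=1$. For each $i$, the series (A.8) has a term at scale $\asymp\delta_i$ whose bump equals one at $y(\zeta_i)$ and vanishes at all the earlier points. These terms are necessarily distinct.

Condition on all other coefficients, and integrate out the selected ones in the order $p,p-1,\dots,1$. This gives
$$\Pr\{|F_j(\zeta_i)|\le\eta\text{ for all }i\}\le\prod_{i=1}^p\min(1,C\eta\delta_i^{-\beta}).$$
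Since $\beta>1$, the integral of the $i$th factor over $\zeta_i$ is $O(i\eta^{1/\beta})$. Integrating in the same order shows that the $p$th moment of the measure in question is at most $(Cp\eta^{1/\beta})^p$.

Take $p$ to be a large multiple of $\log n$. Markov's inequality then gives the desired bound with failure probability below any prescribed power of $1/n$. Apply this, with a constant multiple of $\eta$, to a $1/n$-net of the parameters $(y_0,e,t_0,t_1)$. Only bounded $t_0$ matter, so the net has polynomial size. The Lipschitz property extends the bound to all lines. ∎

For $I\in\mathcal I_k$ with $k\ge1$, let $f^{-I}$ be the image obtained by deleting the terms of $I$ and of all its descendants. Then $|Xf(L)-Xf^{-I}(L)|\le D_I(L)$, where
$$D_I(L)=\operatorname{length}\{(y,x_d)\in L:\ y\in I,\ |x_d-g_{k-1}(y)|\le C\eta_k\}.$$
Let $W_I(L)$ be the average of $D_I(L)^2$ over the offset and tilt of the parent of $I$, with $L$ held fixed. It depends only on $L$, the base surface, and coefficients of levels at most $k-2$.

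**Lemma 8.** *With prior probability $1-o(1)$, for all lines $L$ and all $1\le k\le K$,*
$$\sum_{I\in\mathcal I_k}W_I(L)\lesssim\eta_k^2\,\eta_{k-1}^{-\rho}\log^2n.$$

*Proof.* For a steep line, $\sum_ID_I\lesssim\eta_k$, which suffices. For any other line, $D_I^2$ is at most a constant times the measure of the pairs $(\zeta,\zeta')$ over $I$ at which both $|F_{k-1}(\zeta)|$ and $|F_{k-1}(\zeta')|$ are at most $C\eta_k$.

Let $\tilde F$ be $F_{k-1}$ with all offsets of level $k-1$ set to zero. The bump of the parent equals one on $I$. So such a pair satisfies
$$|F_{k-2}(\zeta)|\le C'\eta_{k-1},\qquad|\tilde F(\zeta)-\tilde F(\zeta')|\le2C\eta_k,$$
and it confines the offset of the parent to an interval of length $O(\eta_k/\eta_{k-1})$. Averaging over that offset gives
$$\sum_IW_I(L)\lesssim\frac{\eta_k}{\eta_{k-1}}\iint1\{|F_{k-2}(\zeta)|\le C'\eta_{k-1}\}\,\Pr\{|\tilde F(\zeta)-\tilde F(\zeta')|\le2C\eta_k\}\,d\zeta'\,d\zeta.$$
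The integral is over pairs lying above a common $I$, and the probability is over the tilts of level $k-1$.

Suppose $\beta\ge2$. For fixed tilts and fixed $\delta=\zeta'-\zeta$, the function $\tilde F(\zeta+\delta)-\tilde F(\zeta)$ is monotone in $\zeta$, with derivative at least $|\delta|/16$ in absolute value. The double integral is therefore
$$\lesssim\int_{-2}^2\min(1,\eta_k/|\delta|)\,d\delta\lesssim\eta_k\log n.$$
This proves the lemma when $\rho=1$.

Suppose $\beta<2$. The component of the parent's tilt along $e$ has a bounded density. Hence the probability is
$$\lesssim\min\Big\{1,\ \frac{\eta_k\ell_{k-1}}{\eta_{k-1}|\zeta-\zeta'|}\Big\}.$$
Its integral over $\zeta'$ is $O(\eta_k\ell_{k-1}\eta_{k-1}^{-1}\log n)$. By Lemma 7, the variable $\zeta$ ranges over a set of measure $O(\ell_{k-1}\log n)$. Since $\ell_{k-1}^2/\eta_{k-1}^2\asymp\eta_{k-1}^{-\rho}$, the lemma follows. ∎

#### Plans with $K$ stages

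Fix a plan and an estimator. Let $\mathbb P$ be the joint law of the coefficients, the randomization and the data. Write $k(i)$ for the stage of observation $i$. For a chain $I_0\supset I_1\supset\dots\supset I_K$ with $I_k\in\mathcal I_k$, put
$$U_i=\sum_{j\le i}W_{I_{k(j)}}(L_j),$$
and let $U$ be the final value. By Lemma 8 and (A.9), the average of $U$ over all chains is $O(1/\log n)$, outside an event of probability $o(1)$. With $\delta_n=(\log n)^{-1/2}$, Markov's inequality gives
$$\operatorname{ave}_{\text{chains}}\ \mathbb P(U>\delta_n)\to0.\tag{A.10}$$

For a fixed chain, we define two other laws with the same prior and the same plan.

- Under $\mathbb Q$, the responses of stage $k$ are generated from $f^{-I_k}$.
- Under $\tilde{\mathbb P}$, response $i$ is generated from $f$ if $U_i\le\delta_n$, and from $f^{-I_{k(i)}}$ otherwise.

The second law is well defined, because $U_i$ is determined before response $i$ is drawn. The laws $\mathbb P$ and $\tilde{\mathbb P}$ agree on $\{U\le\delta_n\}$, so their total variation distance is at most $\mathbb P(U>\delta_n)$. By the chain rule,
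$$\mathrm{KL}(\mathbb Q\,\|\,\tilde{\mathbb P})\le\frac1{2\sigma^2}\sum_{k=1}^K\sum_iE_{\mathbb Q}\big[1\{k(i)=k,\ U_i\le\delta_n\}\,D_{I_k}(L_i)^2\big].$$

Under $\mathbb Q$, the data before stage $k$ do not involve the offset or tilt of $I_{k-1}$. Neither do the lines of stage $k$, nor the functions $W_{I_1},\dots,W_{I_k}$. In each term we may therefore integrate out this offset and tilt, which replaces $D_{I_k}^2$ by $W_{I_k}$. By the definition of $U_i$, the resulting sum is at most $\delta_n$. Pinsker's inequality and (A.10) now give
$$\operatorname{ave}_{\text{chains}}\ \mathrm{TV}(\mathbb P,\mathbb Q)\to0.\tag{A.11}$$

Under $\mathbb Q$, the offset $\xi_{I_K}$ is independent of the data, the randomization and all other coefficients. Changing it by at least $1/2$ changes the image on $I_K\times\mathbb R$ by at least $c\ell_K^{d-1}\eta_K$ in squared $L^2$ norm. Given everything else, the offsets for which
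$$\int_{I_K\times\mathbb R}(\hat f-f)^2<\tfrac14c\,\ell_K^{d-1}\eta_K$$
thus form a set of diameter at most $1/2$. This event has $\mathbb Q$-probability at most $1/4$. By (A.11), its $\mathbb P$-probability is at most $1/4+o(1)$ on average over $I_K\in\mathcal I_K$. Summing over these disjoint cubes shows that the Bayes risk is $\gtrsim\eta_K\asymp\bar n^{-\gamma_K}$.

#### Sequential plans

Use the same prior with levels 0 and 1 only, but take $\ell_1=\bar n^{-\gamma_\infty/\beta}/(4d)$ and $\eta_1=\varepsilon\ell_1^\beta$. Under $\mathbb Q$, generate all responses from $f^{-I_1}$. Take $W_I=D_I^2$, with no averaging. The divergence bound then holds without any restriction on the stages.

By Lemma 7 and the bound for steep lines, with probability $1-o(1)$ every line satisfies
$$\sum_ID_I(L)^2\le\Big(\sum_ID_I(L)\Big)^2\lesssim\eta_1^{2/b}\log^2n.$$
Since $\ell_1^{d-1}\eta_1^{2/b}\asymp1/\bar n$, both (A.10) and (A.11) hold. The risk is $\gtrsim\eta_1\asymp\bar n^{-\gamma_\infty}$.

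Finally, put $v=\bar n^{-1/(2\alpha+d+1)}$ and place $\asymp v^{-d}$ disjoint grid cubes $I$ of side $v$ in $B(0,1)$. Take
$$u_+=u_-=\varepsilon v^\alpha\sum_I\xi_I\phi_I,$$
where $\phi_I$ is a fixed nonzero smooth bump rescaled to $I$. Let $f^{-I}$ omit the term of $I$, and put $W_I=(Xf-Xf^{-I})^2$.

A line meets $O(1/v)$ cubes, so $\sum_IW_I(L)\lesssim v^{2\alpha+1}$. The average of $U$ over $I$ is then $O(nv^{2\alpha+d+1})=O(\log^{-3}n)$, and (A.11) follows as before. Changing $\xi_I$ by at least $1/2$ changes the image on $I$ by $\gtrsim v^{2\alpha+d}$ in squared norm. The risk is therefore $\gtrsim v^{2\alpha}=\bar n^{-2\alpha/(2\alpha+d+1)}$. ∎
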